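\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}\newcommand{\1}{\mathbf 1}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}\newcommand{\ngl}{\mathrm{negl}}\newcommand{\ii}{\mathrm i}

\title{Gaussian multiplicative chaos in internal diffusion limited aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sites which join the planar internal DLA cluster logarithmically early or logarithmically late converge, after a deterministic normalization, to a Gaussian multiplicative chaos measure. This holds for every subcritical value of the thickness. The main step is to split the arrival time of a site into a Gaussian part and an independent local part, outside an event of superpolynomially small probability. The splitting also gives the large deviations of a single arrival time up to a factor $1+o(1)$.
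\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
The \emph{thick points} of a log-correlated field are the points where it exceeds a fixed fraction of its maximum. They are expected to be distributed, in the limit, according to a Gaussian multiplicative chaos (GMC) measure \cite{Kah,Ber,Sh}. This is known for the discrete Gaussian free field \cite{BL} and for the local times of planar Brownian motion \cite{Jego}. It is also known for fields whose complex exponential moments can be computed precisely, such as the logarithm of the characteristic polynomial of a random unitary matrix \cite{JLW}. Here we consider a growth model, for which no such formulas are available.

Internal diffusion limited aggregation \cite{MD,DF} is the following sequence of subsets of $\Z^2\subset\C$. We set $A(0)=\emptyset$, and obtain $A(n)$ from $A(n-1)$ by adding the first site outside $A(n-1)$ visited by a new simple random walk from the origin. Write $A(t)=A(\lfloor t\rfloor)$ and $B_s=\{z\in\Z^2:|z|<s\}$. Lawler, Bramson and Griffeath \cite{LBG} proved that $A(\pi s^2)$ is close to $B_s$. The error at a site $x$ is measured by its \emph{lateness}, which we normalize as
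\[
X(x)=\sqrt{2\pi}\,\Big(\sqrt{\tau(x)/\pi}-|x|\Big),\qquad \tau(x)=\min\{n:x\in A(n)\}.
\]
Almost surely $X(x)=O(\log|x|)$, by the work of Jerison, Levine and Sheffield \cite{JLS1} and of Asselah and Gaudilli\`ere \cite{AG1}. When tested against smooth functions, the lateness converges to a log-correlated Gaussian field, the augmented Gaussian free field \cite{JLS2}. See \cite{LS,BSY} for related results on cylinders.

These theorems say little about the sites where $X$ is of logarithmic size, since smooth averages do not see them. For a single site, the best estimate we know of is a Gaussian upper bound on the probability of being late, with an unspecified constant in the exponent \cite{AG2}. Even the existence of logarithmically early and late sites is only conjectured in \cite{JLS1,AG2}. The comparison with the free field suggests a much more precise question.

\begin{problem}\label{prob}
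For $\gamma\neq0$, call a site $x$ \emph{$\gamma$-thick at scale $r$} if $X(x)/\gamma\ge\log r$. Such a site is late if $\gamma>0$ and early if $\gamma<0$. How many thick sites does $B_r$ contain, and where are they located?
\end{problem}

\subsection{Main results}
Let $W$ be a real white noise on $\C$, and let $\cP(w,z)=(|z|^2-|w|^2)/|z-w|^2$ be the Poisson kernel. For $z\ne0$ and $0<t<1$, set
\begin{equation}\label{G}
G_t(z)=\frac1{\sqrt{2\pi}\,|z|}\int_{|w|<(1-t)|z|}\big(\cP(w,z)-1\big)\,W(dw).
\end{equation}
Expanding $\cP(w,z)-1=2\operatorname{Re}\sum_{k\ge1}(w/z)^k$ gives, with $\varrho=\min((1-t)|z|,(1-t')|z'|)$,
\begin{equation}\label{cov}
\E\, G_t(z)G_{t'}(z')=\mathsf C\Big(\frac{\varrho^2}{z\bar z'}\Big),\qquad \mathsf C(u)=|u|\operatorname{Re}\sum_{k\ge1}\frac{u^k}{k+1}.
\end{equation}
The function $\mathsf C(u)+\log|1-u|$ extends continuously to the closed unit disc, so the limit $G$ of $G_t$ as $t\to0$ is log-correlated. It is $\sqrt{2\pi}$ times the augmented free field of \cite{JLS2}, with the averages over circles centered at $0$ removed. For $|\gamma|<2$, its GMC measure is
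\[
\mu_\gamma(dz)=\lim_{k\to\infty}M_k(z)\,dz,\qquad M_k(z)=\frac{\exp(\gamma G_{e^{-k}}(z))}{\E\exp(\gamma G_{e^{-k}}(z))}.
\]
Our proof shows that this limit exists in $L^1$. By \cite{Sh}, it agrees with the one obtained from the usual regularizations.

We first describe the law of $X$ at one site.

\begin{theorem}\label{thm:one}
For every $\gamma\in\R$ there is a continuous function $\Psi_\gamma>0$ on the unit circle such that, as $|x|\to\infty$,
\begin{equation}\label{mom}
\E\big[e^{\gamma X(x)};\,|X(x)|\le(|\gamma|+1)\log|x|\big]=\Psi_\gamma\big(\tfrac x{|x|}\big)\,|x|^{\gamma^2/2}\Big(1+O\big((\log|x|)^{-1/2}\big)\Big).
\end{equation}
Moreover, for $\gamma\ne0$,
\[
\P\big(X(x)/\gamma\ge\log|x|\big)\sim\frac{\Psi_\gamma(x/|x|)}{|\gamma|\sqrt{2\pi\log|x|}}\,|x|^{-\gamma^2/2}.
\]
\end{theorem}

Our main result solves Problem \ref{prob} throughout the subcritical range.

\begin{theorem}\label{thm:main}
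Let $0<|\gamma|<2$. As $r\to\infty$,
\[
\frac{|\gamma|\sqrt{2\pi\log r}}{r^{2-\gamma^2/2}}\sum_{x\in\Z^2}\1\{X(x)/\gamma\ge\log r\}\,\delta_{x/r}\ \longrightarrow\ \Psi_\gamma\big(\tfrac z{|z|}\big)\,|z|^{\gamma^2/2}\,\mu_\gamma(dz)
\]
in distribution, for the vague topology on $\C$.
\end{theorem}

In particular, the number of $\gamma$-thick sites in $B_r$, divided by $r^{2-\gamma^2/2}/\sqrt{\log r}$, has a nondegenerate limit law. The lattice enters only through $\Psi_\gamma$. We have no formula for this function, and we do not know whether it is constant. The critical case $|\gamma|=2$ is not treated.

\subsection{Notation and general assumptions}
We write $\ell=\log r$ and $\eps=\ell^{-1/2}$, and $H$ denotes a number in $[\ell^{100},\ell^{100}+1]$. No exponent is optimized. A quantity is \emph{negligible}, written $\ngl$, if it is $O(r^{-n})$ for every $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All estimates are uniform in the points and other varying parameters involved. The constants $c,C>0$ may depend on the fixed parameters.

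Fix a compact set $K\subset\C\setminus\{0\}$. For $z\in K$, let $[z]$ be the site nearest to $rz$. With $x=[z]$, put $G_*(z)=G_{H/|x|}(x/r)$. By \eqref{cov}, its variance is
\begin{equation}\label{v}
v_x=\log\frac{|x|}{2eH}+O\Big(\frac H{|x|}\Big).
\end{equation}
Also by \eqref{cov}, for $z,z'\in K$ and $t,t'\le\frac12$,
\begin{equation}\label{cov2}
\E\, G_t(z)G_{t'}(z')=-\log(|z-z'|+t+t')+O(1).
\end{equation}
This remains true for $G_*$, with $t=H/r$.

The passage to GMC uses only the following two properties of a real random field $X$ on $\Z^2$, which is coupled with $W$ for each $r$.

\begin{assumption}\label{as1}
To each site $x=[z]$, $z\in K$, is attached a probability measure $\cL_x$ on $[-\ell^{0.96},\ell^{0.96}]$. For every fixed $\gamma\in\R$, it satisfies $\log\int e^{\gamma s}\cL_x(ds)=O(\log\ell)$.
\end{assumption}

\begin{assumption}\label{as2}
Fix $\delta\in(0,1)$. Let $Z\subset K$ consist of one point, or of two points whose moduli differ by at least $r^{\delta-1}$. On an extension of the probability space there are a copy $\tilde G$ of $G$ and variables $\xi_z$ with laws $\cL_{[z]}$, $z\in Z$, all mutually independent, such that w.o.p., for $z\in Z$,
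\[
|X([z])-\tilde G_*(z)-\xi_z|+|G_*(z)-\tilde G_*(z)|+\max_{1\le k\le(1-\delta)\ell}|G_{e^{-k}}(z)-\tilde G_{e^{-k}}(z)|\le C\eps.
\]
\end{assumption}

\subsection{A general result}
Let $p_x=\P(X(x)/\gamma\ge\ell)$ and $I(z)=\1\{X([z])/\gamma\ge\ell\}/p_{[z]}$.

\begin{theorem}\label{thm:gen}
Suppose that Assumptions \ref{as1} and \ref{as2} hold, and let $\gamma\neq0$. Uniformly for $x=[z]$ with $z\in K$,
\begin{equation}\label{p}
p_x\sim\bar p_x:=\frac{e^{\gamma^2v_x/2}\,r^{-\gamma^2}}{|\gamma|\sqrt{2\pi\ell}}\int e^{\gamma s}\cL_x(ds).
\end{equation}
If $|\gamma|<2$ and $f$ is continuous and supported in $K$, then $\E\big|\int fI\,dz-\mu_\gamma(f)\big|\to0$.
\end{theorem}

\subsection{Organization of the paper}
Section \ref{sec:steps} reduces Theorem \ref{thm:gen} to three moment estimates, which are proved in Section \ref{sec:proof}. Section \ref{sec:idla} contains most of the work. There we verify the assumptions for internal DLA and deduce Theorems \ref{thm:one} and \ref{thm:main}. Its key point, Lemma \ref{lem:ex}, is that particles lying well inside the cluster affect the fate of a site $x$ only through the sum of $\cP(\cdot,x)$ over their positions. The random walk estimates are in Appendix \ref{app}.

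\section{Main steps of the proof of Theorem \ref{thm:gen}}\label{sec:steps}

\subsection{Notation}
We use a truncated second moment as in \cite{Ber}. The three-step comparison of a level set with an exponential weight is taken from \cite{JLW}.

The assumptions are preserved when all signs are changed, so we take $\gamma>0$. For $\gamma<2$, choose $\delta\in(0,\gamma\wedge1)$ so small that
\begin{equation}\label{delta}
\beta:=\gamma^2-\tfrac12(\gamma-\delta)^2<2,\qquad \gamma^2\delta<(1-\delta)\min(1,2-\beta).
\end{equation}
A \emph{weight} $Y$ is either $M_k$, which has \emph{index} $k$, or $I$, which has index $k_*=\lfloor(1-\delta)\ell\rfloor$. Fix an integer $k_0\ge1$. If $Y$ has index $k\ge k_0$, let
\[
\hat Y(z)=Y(z)\,\1\{G_{e^{-j}}(z)\le(\gamma+\delta)j\ \text{ for }k_0\le j\le k\}.
\]
We always let $r\to\infty$ before letting the indices of the weights $M_k$ tend to infinity. Thus all indices are at most $k_*$.

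\subsection{Step 1, Inserting the barrier}
\begin{proposition}\label{p1}
For every weight $Y$ and $z\in K$, we have $\E[Y(z)-\hat Y(z)]\le Ce^{-\delta^2k_0/2}+\ngl$, with $C$ independent of $k_0$.
\end{proposition}

\subsection{Step 2, Nearby points}
\begin{proposition}\label{p2}
Let $Y,Y'$ be weights and $z,z'\in K$. If neither weight is $I$, or if $||z|-|z'||\ge r^{\delta-1}$, then
\[
\E[\hat Y(z)\hat Y'(z')]\le C_{k_0}|z-z'|^{-\beta}.
\]
In the remaining case, this expectation is at most $r^{\gamma^2\delta+o(1)}(|z-z'|\vee r^{\delta-1})^{-\beta}$.
\end{proposition}
The first bound is integrable on $K^2$. The integral of the second over $\{||z|-|z'||<r^{\delta-1}\}$ is at most $r^{\gamma^2\delta-(1-\delta)\min(1,2-\beta)+o(1)}$, which tends to $0$ by \eqref{delta}.

\subsection{Step 3, Separated points}
\begin{proposition}\label{p3}
Fix $z,z'\in K$ with $|z|\ne|z'|$. As the indices tend to infinity, $\E[\hat Y(z)\hat Y'(z')]$ converges to a limit which does not depend on the types of the two weights.
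\end{proposition}

Expanding the squares and using dominated convergence, we obtain from Steps 2 and 3
\[
\lim_{k,k'\to\infty}\E\Big|\int f(\hat M_k-\hat M_{k'})\Big|^2=0,\qquad
\lim_{k\to\infty}\limsup_{r\to\infty}\E\Big|\int f(\hat I-\hat M_k)\Big|^2=0.
\]
Now use Step 1 and let $k_0\to\infty$. It follows that $\int fM_k$ is Cauchy in $L^1$, and that $\int fI$ approaches its limit $\mu_\gamma(f)$ in $L^1$. It remains to prove \eqref{p} and the three propositions.

\section{Proof of Theorem \ref{thm:gen}}\label{sec:proof}

\subsection{Reduction to Gaussian weights}
Let $\varphi(s)=e^{-\gamma s}\1\{s\ge0\}$ and $M_*(z)=e^{\gamma G_*(z)-\gamma^2v_x/2}$, where $x=[z]$. Define $\tilde M_*$ in the same way from $\tilde G$. For any real $\theta$,
\begin{equation}\label{id}
\frac{\1\{\tilde G_*(z)+\xi_z\ge\gamma\ell+\theta\}}{\bar p_x}=e^{-\gamma\theta}\,\tilde M_*(z)\,\frac{e^{\gamma\xi_z}}{\E e^{\gamma\xi_z}}\,\Lambda(z),
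\end{equation}
where $\Lambda(z)=\gamma\sqrt{2\pi\ell}\,\varphi(\tilde G_*(z)+\xi_z-\gamma\ell-\theta)$. By Assumption \ref{as2}, w.o.p.\ $\1\{X(x)\ge\gamma\ell\}/\bar p_x$ lies between the values of \eqref{id} at $\theta=\pm C\eps$. The exceptional events contribute negligibly to the expectations below, because the integrands have second moments at most polynomial in $r$. We may therefore work with \eqref{id} and drop the tildes, at the cost of factors $1+o(1)$ and of moving the barrier by $O(\eps)$.

Weighting the probability measure by the exponential of a Gaussian variable shifts the means of $G$ and preserves its covariances. Weighting it by $e^{\gamma\xi_z}$ keeps $\xi_z$ independent of the other variables. Under the weighted law, $\xi_z=o(\sqrt\ell)$ in probability, because $\E e^{\gamma\xi_z+|\xi_z|}\le\ell^C\,\E e^{\gamma\xi_z}$ by Assumption \ref{as1}.

After weighting by $M_*(z)e^{\gamma\xi_z}$, the variable $G_*(z)$ is Gaussian with mean $\gamma v_x$ and variance $v_x=\ell+O(\log\ell)$. Since $\int\varphi=1/\gamma$, the conditional mean of $\Lambda(z)$ given $\xi_z$ is bounded and tends to $1$ in probability. This proves \eqref{p}, for every $\gamma>0$.

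Next, let $Z$ be as in Assumption \ref{as2}. By \eqref{cov2}, the covariance matrix of $(G_*(z))_{z\in Z}$ is at least $c\ell$ times the identity. Its density is thus at most $C\ell^{-|Z|/2}$. Hence any product of the factors $\Lambda(z)$, $z\in Z$, has bounded expectation, whatever the means and the values of $\xi_z$. Attach a weight $Y_z$ to each $z\in Z$. Let $\bar Y_z=M_*$ if $Y_z=I$, and $\bar Y_z=Y_z$ otherwise. For $z_0\in Z$, $j\le k_*$ and $|\alpha|\le\gamma$, we have shown that
\begin{equation}\label{key}
\E\Big[e^{\alpha G_{e^{-j}}(z_0)}\prod_{z\in Z}Y_z(z)\Big]\le C\,\E\Big[e^{\alpha G_{e^{-j}}(z_0)}\prod_{z\in Z}\bar Y_z(z)\Big]+\ngl.
\end{equation}

\subsection{Proof of Proposition \ref{p1}}
Let $j$ be at most the index of $Y$. By \eqref{key} with $\alpha=\delta$ and \eqref{cov2},
\begin{equation}\label{tail}
\E\big[Y(z);\,G_{e^{-j}}(z)>(\gamma+\delta)j\big]\le Ce^{(\delta\gamma+\delta^2/2-\delta(\gamma+\delta))j}+\ngl=Ce^{-\delta^2j/2}+\ngl.
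\end{equation}
Sum over $j\ge k_0$. \qed

\subsection{Proof of Proposition \ref{p2}}
Let $j$ be the minimum of $\lfloor\log|z-z'|^{-1}\rfloor$ and the two indices. Let $\sigma$ be the covariance of the two Gaussian variables that define $\bar Y(z)$ and $\bar Y'(z')$. If $j<k_0$, we drop the barrier and use $\sigma\le C_{k_0}$. Otherwise we bound the barrier by $\exp(\alpha((\gamma+\delta)j-G_{e^{-j}}(z)))$, with $\alpha=\gamma-\delta$. By \eqref{cov2},
\[
\E\big[\bar Y(z)\bar Y'(z')e^{\alpha((\gamma+\delta)j-G_{e^{-j}}(z))}\big]\le Ce^{\gamma^2\sigma+(\alpha(\gamma+\delta)-2\alpha\gamma+\alpha^2/2)j}=Ce^{\beta j+\gamma^2(\sigma-j)}.
\]
In the first case of the proposition, $\sigma\le j+C$, and we conclude by \eqref{key} if one of the weights is $I$. In the remaining case, $\sigma\le j+\delta\ell+C$. Here we use Assumption \ref{as2} at one point at a time. It gives $X([z])\le G_*(z)+o(\ell)$, and hence $I(z)\le r^{o(1)}M_*(z)$, w.o.p. \qed

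\subsection{Proof of Proposition \ref{p3}}
Since $z,z'$ are fixed, \eqref{tail} remains true with the extra factor $Y'(z')$, with a constant depending on $z,z'$. So we may end both barriers at a fixed index $k_1$, with an error $O(e^{-\delta^2k_1/2})$. They then depend only on the fixed Gaussian vector $\mathbf G=(G_{e^{-j}}(z),G_{e^{-j}}(z'))_{k_0\le j\le k_1}$.

Weight the measure by $\bar Y(z)\bar Y'(z')$ and by the factors $e^{\gamma\xi}/\E e^{\gamma\xi}$ coming from \eqref{id}. By \eqref{cov}, the total mass and the new mean of $\mathbf G$ converge to limits that do not depend on the types of the weights.

The covariances of $G_*(z)$ and $G_*(z')$ with $\mathbf G$ and with each other are bounded. Given $\mathbf G$, the variables $G_*$ that occur in the factors $\Lambda$ are therefore Gaussian with covariance $\ell\,\mathrm{Id}+O(\log\ell)$, and their means are $\gamma\ell+o(\sqrt\ell)$ in probability. Thus the conditional expectation of the product of the factors $\Lambda$ is bounded and tends to $1$ in probability.

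The boundary of the barrier event is null for the limit law of $\mathbf G$. We thus obtain a common limit for each $k_1$, and we conclude by letting $k_1\to\infty$. \qed

\section{Verification of the assumptions for internal DLA}\label{sec:idla}

Fix $\kappa\in(0,\frac13]$. In this section $x$ is a site with $r^\kappa\le R:=|x|\le r^2$. We set
\[
\rho=R-H,\qquad a=\ell^{1.1},\qquad \cP=\cP(\cdot,x).
\]
Note that $\cP(0)=1$, and that $0<\cP(z)\le2R/(R-|z|)$ for $|z|<R$. We write $B(y,s)=y+B_s$.

\subsection{Known results}
We use the following facts.

(F1) \emph{The abelian property} \cite{DF}. A configuration $\eta$ is a finite collection of particles on $\Z^2$, and $\eta(f)$ is the sum of $f$ over their positions. Let particles that share a site make random walk steps until all are at distinct sites. The law of the final set $\cS(\eta)$ does not depend on the order of the steps. This is also true if particles are frozen on leaving a given set. In particular, $\cS(\eta)$ is stochastically increasing in $\eta$, and $\cS(\eta+\delta_z)$ is obtained by running a walk from $z$ until it leaves $\cS(\eta)$.

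(F2) \cite[Theorem 1]{JLS1}. For each $n$ there is $C_n$ such that, for large $s$, the inclusions $B_{s-C_n\log s}\subset A(\pi s^2)\subset B_{s+C_n\log s}$ hold with probability at least $1-s^{-n}$.

(F3) \cite{FU,KS}. The potential kernel $\mathfrak a$, whose discrete Laplacian is $\delta_0$, satisfies
\[
\mathfrak a(z)=\frac2\pi\log|z|+\mathrm{const}-\frac{\operatorname{Re}z^4}{6\pi|z|^6}+O(|z|^{-4}).
\]

(F4) \cite[Lemma 6.3.7]{LL}. A walk from $0$ leaves $B_s$ at any given site of its outer boundary with probability between $c/s$ and $C/s$.

(F5) \emph{The divisible sandpile} \cite{LP}. There are a constant $c_0$ and functions $\1_{B_{s-c_0}}\le\chi_s\le\1_{B_{s+c_0}}$ such that $\sum\chi_sf\le\pi s^2f(0)$ whenever $f$ is discrete superharmonic on $B_{s+c_0}$.

(F6) \cite[Theorem 4]{KMT}. Independent uniform variables $U_i$ on $[0,1]$ can be coupled with a Brownian sheet $\mathcal W$ so that, with probability at least $1-Ce^{-cy}$,
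\[
\max_{k\le n}\sup_{0\le u\le1}\Big|\sum_{i\le k}(\1\{U_i\le u\}-u)-\mathcal W(u,k)+u\mathcal W(1,k)\Big|\le(C\log n+y)\log n.
\]

(F7) \emph{Freedman's inequality} \cite{Fr}. Suppose a martingale starts at $0$, has increments bounded by $b$, and has conditional variances summing to at most $\sigma^2$. Then its modulus exceeds $t$ with probability at most $2\exp(-t^2/(2\sigma^2+2bt))$.

\smallskip
By (F2), w.o.p.
\begin{equation}\label{ap1}
B_{s-a}\subset A(\pi s^2)\subset B_{s+a}\qquad\text{for all }r^{\kappa/5}\le s\le3r^2.
\end{equation}
A set $D$ with $B_\rho\subset D\subset B_{\rho+2a}$ therefore lies w.o.p.\ between $A(\pi(\rho-a)^2)$ and $A(\pi(\rho+3a)^2)$. By (F1), for $0\le n\le R^2$, w.o.p.
\begin{equation}\label{ap2}
B_{s-5a}\subset\cS(\1_D+n\delta_0)\subset B_{s+5a},\qquad s=\sqrt{\rho^2+n/\pi}.
\end{equation}

As in \cite{JLS1}, we need a discrete harmonic version of $\cP$. Let $Q_x(z)=\pi\,x\cdot\nabla\mathfrak a(x-z)-1$, where $\nabla$ is the gradient formed with central differences. This function is discrete harmonic for $|z-x|\ge2$. Since $\cP(z)=2x\cdot(x-z)/|x-z|^2-1$, (F3) gives
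\begin{equation}\label{Q}
Q_x(z)=\cP(z)+O(R|x-z|^{-3}).
\end{equation}
In particular, $Q_x>0$ on $B_{R-C}$, and the sum of $|Q_x-\cP|$ over $B_{R-H/2}$ is $O(R/H)$.

\subsection{Exchanging particles}
Let $p(\eta)=\P(x\in\cS(\eta))$.

\begin{lemma}\label{lem:ex}
Let $\zeta,\eta,\eta'$ be configurations of at most $r^C$ particles, with $\eta,\eta'$ supported in $B_{R-H/2}$. Suppose that w.o.p.\ $B_{R-\ell^3}\subset\cS(\zeta)$ and $\cS(\zeta+\eta+\eta')\subset B_{R+\ell^3}$. If
\[
(1+\ell^{-2})\,\eta(\cP)+\ell^{-2}R\le\eta'(\cP),
\]
then $p(\zeta+\eta)\le p(\zeta+\eta')+\ngl$.
\end{lemma}

\begin{proof}
We replace one particle at a time, in the manner of Lindeberg. Let $b=\ell^{10}$, and choose $x^*\in B_{R-b^9}$ within distance $3$ of $(1-b^9/R)x$. Then $\cP(x^*)\sim2R/b^9$, so $q=\cP/\cP(x^*)$ is at most $\frac12$ on $B_{R-H/2}$.

Let $e_A(z)$ be the probability that a walk from $z$ leaves $A$ at $x$. By (F1), for any configuration $\theta$,
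\[
p(\theta+\delta_z)-p(\theta)=\E\big[e_{\cS(\theta)}(z);\,x\notin\cS(\theta)\big].
\]
Suppose that $\zeta\le\theta\le\zeta+\eta+\eta'+2\ell^9\delta_{x^*}$. Each particle at $x^*$ increases the outer radius by at most $1$, so $B_{R-b}\subset\cS(\theta)\subset B_{R+b}$ w.o.p. Lemma \ref{lem:exit} then gives, for $z\in B_{R-H/2}$,
\[
p(\theta+\delta_z)-p(\theta)=(1+O(b^{-3}))\,q(z)\,\big(p(\theta+\delta_{x^*})-p(\theta)\big)+\ngl.
\]
Hence, up to a negligible error, $p$ does not decrease if a particle at $z$ is replaced by a particle at $x^*$ that is present with probability $(1+\ell^{-4})q(z)$. It does not increase if this probability is $(1-\ell^{-4})q(z)$.

Split $\eta$ into $k\le1+\eta(q)/(\ell^9-1)$ batches, each of $q$-mass at most $\ell^9$. By the hypothesis, $\eta'$ contains $k$ disjoint batches with $q$-masses between $(1+\ell^{-3})\ell^9$ and $(1+\ell^{-3})\ell^9+1$. Let $N=\lfloor(1+\frac12\ell^{-3})\ell^9\rfloor$.

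Apply the first replacement, independently, to all particles of a batch of $\eta$. By (F7), w.o.p.\ this produces at most $N$ particles at $x^*$. Similarly, the second replacement applied to a batch of $\eta'$ produces w.o.p.\ between $N$ and $2\ell^9$ particles at $x^*$. So we may exchange the batch of $\eta$ for $N\delta_{x^*}$, and then $N\delta_{x^*}$ for the batch of $\eta'$, while decreasing $p$ only negligibly.

Do this for the $k$ batches in turn. Every intermediate configuration is w.o.p.\ in the range allowed for $\theta$, and there are only polynomially many steps. Finally, add the rest of $\eta'$.
\end{proof}

\subsection{Splitting the arrival time}
Let $A^\circ(n)=\cS(\1_{B_\rho}+n\delta_0)$ be internal DLA started from the full disc $B_\rho$, and let $\tau^\circ$ be the arrival time of $x$ in this process. Put $n_0(x)=\lfloor\pi(\rho+a)^2\rfloor$ and $n_1(x)=\lfloor\pi(R+H)^2\rfloor$. Define
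\[
\xi^\circ_x=\frac{\tau^\circ+\sum_{B_\rho}\cP-\pi R^2}{\sqrt{2\pi}\,R},\qquad
\Phi(x)=-\frac1{\sqrt{2\pi}\,R}\sum_{z\in A(n_0)}(\cP(z)-1).
\]
Attach an independent uniform variable to each walk of the original process. Let $\mathcal F_n$ be generated by the first $n$ walks and their uniform variables. Let $V_x$, $x\in\Z^2$, be further independent uniform variables.

\begin{proposition}\label{split}
There is a variable $\xi_x$ with the law of $\xi_x^\circ$, independent of $\mathcal F_{n_0}$ and measurable with respect to $\mathcal F_{n_1}$ and $V_x$, such that w.o.p.\ $|X(x)-\Phi(x)-\xi_x|\le C\eps$.
\end{proposition}

\begin{proof}
Condition on $\mathcal F_{n_0}$. By \eqref{ap1}, we may assume that $B_\rho\subset A(n_0)\subset B_{\rho+2a}$. Then $\eta=\1_{A(n_0)\setminus B_\rho}$ satisfies $\eta(\cP)\le CaR$. The set $A(n_0+n)$ has the law of $\cS(\zeta+\eta)$, where $\zeta=\1_{B_\rho}+n\delta_0$.

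Let $N_+=\lceil\eta(\cP)+\eps R\rceil$ and $N_-=\lfloor\eta(\cP)-\eps R\rfloor$. If $|n-\pi(R^2-\rho^2)|\le\ell^2R$, then \eqref{ap2} allows us to apply Lemma \ref{lem:ex} to the pairs $(\eta,N_+\delta_0)$ and $(N_-\delta_0,\eta)$. This gives
\[
\P(\tau^\circ\le n+N_-)-\ngl\le\P(\tau(x)\le n_0+n\mid\mathcal F_{n_0})\le\P(\tau^\circ\le n+N_+)+\ngl.
\]
If $N_-\le0$, the first inequality follows from monotonicity instead. The inequalities extend to all $n$, since by \eqref{ap2} both $\tau^\circ$ and $\tau(x)-n_0$ are w.o.p.\ within $CaR$ of $\pi(R^2-\rho^2)$.

Apply the conditional distribution function to $\tau(x)\wedge n_1$, using $V_x$ to split the atoms. The result is uniform and independent of $\mathcal F_{n_0}$. Realize $\tau^\circ$ as the corresponding quantile of its law. Up to negligible probability, $\tau^\circ$ takes only polynomially many values. The inequalities above therefore imply that w.o.p.
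\[
\tau(x)=n_0+\tau^\circ-\eta(\cP)+O(\eps R)=\tau^\circ+\sum_{B_\rho}\cP-\sum_{A(n_0)}(\cP-1)+O(\eps R).
\]
Finally, by \eqref{ap1}, w.o.p.\ $X(x)=(\tau(x)-\pi R^2)/(\sqrt{2\pi}R)+O(a^2/R)$.
\end{proof}

\subsection{The Gaussian part}
Let $s_i=\sqrt{i/\pi}$. Let $Y_i$ be the site where the $i$-th walk settles, and let $Z_i$ be its first site outside $B_{s_i-2a}$. Using the uniform variable attached to this walk, write $\arg Z_i$ as the quantile of a uniform variable $U_i$. The $U_i$ are independent and do not depend on $x$. By Lemma \ref{lem:angle},
\begin{equation}\label{Zw}
|Z_i-w_i|\le Ca,\qquad\text{where }w_i=s_ie^{2\pi\ii U_i}.
\end{equation}
For $z\ne0$, define
\[
F_t(z)=-\frac1{\sqrt{2\pi}\,r|z|}\sum_{i:\ s_i\le(1-t)r|z|}\big(\cP(w_i,rz)-1\big).
\]
The summands are independent and centered. Let $J$ be a set of at most $CRj$ indices, all with $s_i\le R-j\ell^4$, where $j\ge1$. Then $\E\cP(w_i)^2\le2R/(j\ell^4)$ for $i\in J$, and (F7) shows that w.o.p.
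\begin{equation}\label{block}
\Big|\sum_{i\in J}(\cP(w_i)-1)\Big|\le\eps R.
\end{equation}
For this estimate the pole $x$ need not be a lattice point.

\begin{proposition}\label{gauss}
\emph{(i)} W.o.p., $|\Phi(x)-F_{H/R}(x/r)|\le C\eps$.

\emph{(ii)} The $U_i$ can be coupled with $W$ so that w.o.p.\ $|F_t(z)-G_t(z)|\le\eps$ for all $z,t$ with $r^\kappa\le r|z|\le r^2$ and $tr|z|\ge H$.
\end{proposition}

\begin{proof}
(i) By \eqref{Q}, we may replace $\cP-1$ by $Q-Q(0)$ in $\Phi$, where $Q=Q_x$. We first show that $\sum_{i\le n_0}(Q(Y_i)-Q(Z_i))=O(\eps R)$ w.o.p. The terms with $i\le\sqrt R$ contribute $O(\sqrt R)$, because $|Y_i|\le i$.

For larger $i$, discard the term unless $B_{s_i-2a}\subset A(i-1)\subset B_{s_i+2a}$. By \eqref{ap1}, w.o.p.\ nothing is discarded. The resulting terms are martingale differences bounded by $CR/H$. Let $\psi(s)$ be the mean of $Q^2$ at the exit point of $B_s$. Since $Q^2$ is subharmonic, $\psi$ is increasing, and the $i$-th conditional variance is at most $\psi(s_i+2a)-\psi(s_i-2a)$. Also $\psi(\rho+3a)\le CR/H$. Each $s$ belongs to at most $CaR$ of the intervals $[s_i-2a,s_i+2a]$, so the variances sum to at most $CaR^2/H$. Now apply (F7).

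Next, the variables $Q(Z_i)-Q(0)-(\cP(w_i)-1)$ are independent and centered. By \eqref{Q} and \eqref{Zw}, $|Q(Z_i)-\cP(w_i)|\le C(a/H)\cP(w_i)$. Since $\sum_{i\le n_0}\E\cP(w_i)^2\le CR^2\ell$, their sum is $O(\eps R)$ w.o.p., again by (F7). The indices with $s_i>\rho$ are removed by \eqref{block} with $j=a$.

(ii) Let $\mathcal D(u,s)$ be the difference in (F6), with the integer $k$ replaced by a real number $s$. W.o.p., $|\mathcal D|\le\ell^3$ for all $s\le\pi r^4$. Put
\[
f(u,s)=\cP\big(\sqrt{s/\pi}\,e^{2\pi\ii u},rz\big)-1,\qquad T=\pi r^2|z|^2(1-t)^2.
\]
The function $f$ has mean zero in $u$, and $\mathcal D$ vanishes for $u\in\{0,1\}$ and for $s=0$. Integration by parts gives
\[
\sum_{i\le T}f(U_i,i)-\int_{[0,1]\times[0,T]}f\,d\mathcal W=\int_0^T\!\!\int_0^1\mathcal D\,\partial_u\partial_sf\,du\,ds-\int_0^1\mathcal D(u,T)\,\partial_uf(u,T)\,du.
\]
Both derivatives have $L^1$ norm at most $C/t$, so the right side is $O(\ell^3r|z|/H)$. The map $(u,s)\mapsto\sqrt{s/\pi}\,e^{2\pi\ii u}$ preserves area, so it carries $-d\mathcal W$ to a white noise on $\C$. Let $W$ be this noise rescaled by $r$, and compare with \eqref{G}.
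\end{proof}

\subsection{The size of the local part}
We now show that over a height of order $H$, the process $A^\circ$ fluctuates by much less than $\ell$.

\begin{proposition}\label{size}
W.o.p., $|\xi_x^\circ|\le\ell^{0.96}$.
\end{proposition}

\begin{proof}
Let $\Delta=\ell^{0.55}$ and $m=\ell^{0.95}$. For $s\in[\rho,\rho+2H]$, let $N=\lfloor\pi(s^2-\rho^2)\rfloor$. We claim that w.o.p.
\begin{equation}\label{fine}
B_{s-3\Delta}\subset A^\circ(N)\subset B_{s+m}.
\end{equation}
Taking $s=R\pm m$ then gives $\tau^\circ=\pi(R^2-\rho^2)+O(mR)$. This suffices, since $\sum_{B_\rho}\cP=\pi\rho^2+O(R)$ by (F5) and \eqref{Q}.

\emph{The inner bound.} We use the auxiliary walks of \cite{LBG}, with the variance reduction of \cite{AG1}. Fix $y$ with $\rho\le|y|<s-3\Delta$. Let $s'=|y|+\Delta$ and $D=B_{s'}$. Freeze the particles on leaving $D$, which can only decrease the chance that $y$ is occupied.

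Attach an independent walk to each site of $D\setminus B_\rho$, and use it to extend the path of the particle that settles there, if there is one. The $N$ extended paths are independent simple random walks. Let $N_1$ of them, and $N_2$ of the attached walks, hit $y$ before leaving $D$. The event $\mathcal E$ that $y$ stays vacant is independent of $N_2$, and it implies $N_1\le N_2$. Hence $\P(\mathcal E)\,\E e^{-\lambda N_2}\le\E e^{-\lambda N_1}$ for $\lambda>0$.

Let $g$ be the Green function of $D$ with pole $y$, so that the hitting probability from $z$ is $g(z)/g(y)$. Choose $\lambda$ with $1-e^{-\lambda}=\sigma g(y)\le\frac12$. Then
\begin{equation}\label{ghost}
\P(\mathcal E)\le\exp\Big(-\sigma\Big(Ng(0)-\sum_{D\setminus B_\rho}g\Big)+\sigma^2\sum_{D\setminus B_\rho}g^2\Big).
\end{equation}
Lemma \ref{lem:green} with $b=1$ gives $g(0)\ge c\Delta/R$, $g(y)\le C\log\Delta$, and $g(z)\le C\Delta/|z-y|$ for $z\ne y$. So the last sum in \eqref{ghost} is at most $C\Delta^2\log H$. The same lemma gives $g(z)\le C\Delta/|z-y|^2$ on $D\setminus B_{s'-2c_0}$, so the sum of $g$ over this shell is $O(1)$.

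Since $g$ is superharmonic in $D$ and harmonic in $B_\rho$, (F5) yields
\[
\sum_Dg\le\pi s'^2g(0)+C,\qquad\sum_{B_\rho}g\ge\pi(\rho-c_0)^2g(0).
\]
The coefficient of $-\sigma$ in \eqref{ghost} is thus at least $c\Delta^2$. With $\sigma$ a small multiple of $1/\log H$, we get $\P(\mathcal E)\le\exp(-c\Delta^2/\log H)$, which is negligible.

\emph{The outer bound.} As in \cite{JLS1}, we show that a protrusion would have to be thin, and that thin protrusions are unlikely. The cluster is connected, so it suffices to rule out each site $y$ with $s+m\le|y|<s+m+1$. Let $y'$ be the site nearest to $(s+20a)y/|y|$, and let $Q'=Q_{y'}$. This function is positive and harmonic on $B_{s+10a}$, and $Q'\ge cR/a$ on $B(y,m)$.

Stop the process if the upper inclusion of \eqref{ap2} fails. Then $\sum_{A^\circ(n)\setminus B_\rho}(Q'-Q'(0))$ is a martingale with increments at most $CR/a$. Its $n$-th conditional variance is at most $CR/(s+10a-\sqrt{\rho^2+n/\pi})$, and these sum to at most $CR^2\log H$. By (F7), w.o.p.
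\[
\sum_{A^\circ(N)\setminus B_\rho}Q'\le\pi(s^2-\rho^2)+C\Delta R.
\]
By the inner bound and (F5), the sites of $B_{s-3\Delta}$ contribute at least $\pi(s^2-\rho^2)-C\Delta R$ to this sum. Hence w.o.p.\ the cluster has at most $n_*=C\Delta a$ sites in $B(y,m)$. Stop the process also if this number is exceeded.

A walk stays in a given set of $n_*$ sites for $Cn_*$ steps with probability at most $\frac12$, because its $k$-step transition probabilities are at most $C/k$. So it stays there for $T=m\sqrt{n_*}$ steps with probability at most $e^{-cT/n_*}$. It moves a distance $m/5$ within $T$ steps with probability at most $Ce^{-cm^2/T}$. Both bounds are at most $e^{-c\ell^{1/8}}$.

By optional stopping for $Q'$, a new particle reaches $B(y,3m/4)$ with probability at most $Ca/R$. To settle in $B(y,m/2)$, it must then move a distance $m/5$ inside the cluster. Given the past, each particle therefore settles in $B(y,m/2)$ with probability at most $\pi_0=(Ca/R)e^{-c\ell^{1/8}}$.

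If $y$ is occupied, then by connectedness at least $m/3$ particles have settled in $B(y,m/2)$. Since $N\le CRH$, this has probability at most $(N\pi_0)^{m/3}\le\exp(-c\ell^{1.075})$. This proves \eqref{fine}.
\end{proof}

\subsection{Dependence of the local part on the site}
The next result says that the law of $\xi_x^\circ$ is essentially determined by the direction of $x$.

\begin{proposition}\label{dir}
Let $r^{1/3}\le|x|,|x'|\le2r$ and $\big|x/|x|-x'/|x'|\big|\le r^{-1/4}$. Then $H$ can be chosen so that
\[
\P(\xi^\circ_x\le t)\le\P(\xi^\circ_{x'}\le t+C\eps)+r^{-c}\qquad\text{for all }t,
\]
and so that the same holds with $x$ and $x'$ interchanged.
\end{proposition}

\begin{proof}
Primes refer to $x'$. Let $\omega=x/R$, $d=r^{1/100}$ and $V=B(x,d)$. For $|v|\le3d$, the numbers $|x+v|-R$ and $|x'+v|-R'$ differ by at most $r^{-1/5}$. So each lattice vector $v$ has different status in $B_\rho-x$ and $B_{\rho'}-x'$ only for a set of $H$ of measure at most $r^{-1/5}$. There are $O(d^2)$ such vectors. We can thus choose $H$ so that the two sets agree in $B_{3d}$. Now write
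\[
\sqrt{2\pi}\,\xi_x^\circ=\frac{\tau^\circ}R+\frac1R\Big(\sum_{B_\rho}\cP-\pi\rho^2\Big)-2\pi H+\frac{\pi H^2}R.
\]

\emph{The deterministic term.} Let $\mathcal Q$ be the union of the unit squares centered at the sites of $B_\rho$. By Taylor's formula and the mean value property, the second term equals
\[
\frac1R\int(\1_{\mathcal Q}-\1_{|z|<\rho})\,\cP(z)\,dz+O(1/H).
\]
The integrand is supported within distance $1$ of the circle $|z|=\rho$. The region $|z-x|\ge d$ contributes $O(H/d)$. In the remaining region, $\cP(x+v)/R=-2\omega\cdot v/|v|^2-1/R$. There, after translation, $\mathcal Q$ and $\mathcal Q'$ agree, and the two Euclidean discs differ by a set of area $O(dr^{-1/5})$. So the second term changes by $O(1/H)$ when $x$ is replaced by $x'$.

\emph{Localization.} For $\lambda\in[H,10H]$, let $q(\lambda)$ be the probability that $x\in A^\circ(N)$, where $N$ is Poisson with mean $\lambda R$. W.o.p., $|N-\lambda R|\le\eps R$ and $\tau^\circ/R=2\pi H+O(a)$. It therefore suffices to prove that $q(\lambda)\le q'(\lambda+\eps)+r^{-c}$.

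Let $\nu$ be the exit distribution of $B_\rho$ from the origin. Pausing the particles as they leave $B_\rho$ produces independent Poisson numbers of particles, with means $\lambda R\nu(y)$. Restart only those in $V$, and freeze them when they leave $V$. Let $q_V(\lambda)\le q(\lambda)$ be the probability that $x$ is occupied at this stage.

If $x$ is occupied only later, then some particle visits $V^c$ and afterwards $x$. By \eqref{ap2}, w.o.p.\ it does so before leaving $B_{R+H}$. By Lemma \ref{lem:green}, a walk from $z$ hits $x$ before leaving $B_{R+H}$ with probability at most
\[
\frac{CH\,(R+H+3-\omega\cdot z)}{|z-x|^2}.
\]
By (F4), the particles paused outside $V$ contribute $O(H^3/d)$ to the expected number of such visits.

The expected number of particles paused inside $V$ is $O(Hd)$. For each of them, the linear function in the numerator is a nonnegative martingale with initial value $O(H)$. Stopping it at the exit from $V\cap B_{R+H}$ shows that each contributes $O(H^2/d^2)$. Hence $q(\lambda)\le q_V(\lambda)+r^{-c}$.

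\emph{Comparison of the intensities.} The number $q_V(\lambda)$ depends only on $(B_\rho\cap V)-x$ and on the means $\lambda R\nu(y)$, $y\in V$, and it is increasing in the means. It remains to prove that
\begin{equation}\label{nu}
R\,\nu(y)=R'\,\nu'(y-x+x')\,(1+O(H^{-3}))
\end{equation}
for boundary sites $y\in V$. Let $z$ be the site nearest to $y-2H^9\omega$. Apply Lemma \ref{lem:exit} with $A=B_\rho$, pole $y$ and $b=H$. Together with (F4), it shows that a walk from $z$ leaves $B_\rho$ at $y$ with probability
\[
\nu(y)\,\cP(z,y)\,(1+O(H^{-3}))\asymp H^{-9}.
\]
This walk has a probability bounded below of leaving $B_\rho$ at each dyadic scale between $H^9$ and $d$. So it leaves $B(x,2d)$ first with probability at most $r^{-c}$. The corresponding exit probability for $x'$ is therefore the same up to $r^{-c}$. Also, $\cP(z,y)/R$ agrees with its counterpart up to a factor $1+O(r^{-c})$. This proves \eqref{nu}, and hence $q_V(\lambda)\le q'_{V'}(\lambda+\eps)\le q'(\lambda+\eps)$.
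\end{proof}

\subsection{Conclusion}
Let $\cL_x$ be the law of $\xi_x^\circ$ truncated at $\pm\ell^{0.96}$. By Proposition \ref{size}, we may truncate $\xi_x$ in Proposition \ref{split} in the same way. Couple the process with $W$ by Proposition \ref{gauss}(ii).

\begin{proof}[Verification of Assumption \ref{as2}]
Let $Z=\{z,z'\}$ with $|z'|\ge|z|+r^{\delta-1}$, and let $x=[z]$, $x'=[z']$. Then $n_1(x)<n_0(x')$. By Proposition \ref{split}, the four objects
\[
(U_i)_{i\le n_0(x)},\qquad\xi_x,\qquad(U_i)_{n_1(x)<i\le n_0(x')},\qquad\xi_{x'}
\]
are mutually independent, since each is independent of the preceding ones. Keep these $U_i$, and replace all the others by fresh uniform variables. The new sequence is i.i.d.\ and independent of $(\xi_x,\xi_{x'})$. Use it to build $\tilde F$, and then $\tilde G$ by Proposition \ref{gauss}(ii).

At $z$ and at $x/r$, the sums $F_t$ that we need are unchanged. At $z'$ and at $x'/r$, only the terms with $n_0(x)<i\le n_1(x)$ change. Their effect is $O(\eps)$ w.o.p., by \eqref{block} with $j=H$. Propositions \ref{split} and \ref{gauss} now give the assumption. For a single point, we replace all $U_i$ with $i>n_0(x)$.
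\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one} and verification of Assumption \ref{as1}]
The one-point construction works whenever $r^\kappa\le|x|\le r^2$. Thus w.o.p.\ $X(x)=\mathcal N+\xi_x+O(\eps)$, where $\mathcal N$ is a centered Gaussian variable of variance $v_x$, independent of $\xi_x$.

Let $\psi_\gamma(x)$ be the left side of \eqref{mom} divided by $|x|^{\gamma^2/2}$. The truncation in \eqref{mom} makes the contribution of the exceptional event negligible. After weighting by $e^{\gamma\mathcal N}$, the truncation removes only a fraction $O(r^{-c})$ of the mass. By \eqref{v}, for any admissible $H$,
\begin{equation}\label{psi}
\psi_\gamma(x)=(1+O(\eps))\,(2eH)^{-\gamma^2/2}\,\E e^{\gamma\xi_x}.
\end{equation}
Since $|\xi_x|\le\ell^{0.96}$, the additive error $r^{-c}$ in Proposition \ref{dir} changes $\E e^{\gamma\xi_x}$ only by a factor $1+O(r^{-c/2})$. Therefore
\begin{equation}\label{ratio}
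\psi_\gamma(x)=(1+O(\eps))\,\psi_\gamma(x')\qquad\text{for $x,x'$ as in Proposition \ref{dir}.}
\end{equation}

Let $r_j=2^{2^j}$. For $|\omega|=1$, let $x_j(\omega)$ be the site nearest to $r_j\omega$. By \eqref{ratio} with $r=r_{j+1}$, consecutive values $\psi_\gamma(x_j(\omega))$ have ratio $1+O(2^{-j/2})$. They thus converge, uniformly in $\omega$, to a limit $\Psi_\gamma(\omega)\in(0,\infty)$. If $|\omega-\omega'|\le r_j^{-1/2}$, then \eqref{ratio} gives $\Psi_\gamma(\omega)/\Psi_\gamma(\omega')=1+O(2^{-j/2})$, so $\Psi_\gamma$ is continuous. For $r_j\le|x|<r_{j+1}$, comparing $x$ with $x_{j+1}(x/|x|)$ proves \eqref{mom}.

Now \eqref{psi} gives Assumption \ref{as1}, so Theorem \ref{thm:gen} applies. By \eqref{p}, \eqref{v} and \eqref{psi}, uniformly for $x/r$ in a compact subset of $\C\setminus\{0\}$,
\begin{equation}\label{pfin}
p_x\sim\frac{\Psi_\gamma(x/|x|)}{|\gamma|\sqrt{2\pi\ell}}\,\Big|\frac xr\Big|^{\gamma^2/2}r^{-\gamma^2/2}.
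\end{equation}
The choice $r=|x|$ gives the second assertion of Theorem \ref{thm:one}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $f$ be continuous with compact support in $\C\setminus\{0\}$. By \eqref{pfin}, the integral of $f$ against the normalized counting measure is $\int f_rI\,dz$, where $f_r(z)$ converges uniformly to $f(z)\Psi_\gamma(z/|z|)|z|^{\gamma^2/2}$. Since $\E I=1$, Theorem \ref{thm:gen} gives the required convergence.

It remains to control a neighborhood of the origin. Take $\kappa$ with $2\kappa<2-\gamma^2/2$, so that the sites with $|x|<r^\kappa$ contribute $o(1)$. For $r^\kappa\le|x|\le r$ we have $v_x\ge c\ell$. The identity \eqref{id}, the bound $C\ell^{-1/2}$ on the density of $\mathcal N$, and \eqref{psi} then give $p_x\le Cr^{-\gamma^2/2}\ell^{-1/2}$. Hence the expected normalized mass of $\{|z|\le u\}$ is at most $Cu^2+o(1)$ for $u\le1$. The same bound holds for the limit measure, and we let $u\to0$.
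\end{proof}

\appendix
\section{Estimates for simple random walk}\label{app}

Let $\Gamma_A$ be the Green function of a finite set $A\subset\Z^2$. Its continuum analogue for the disc of radius $s$ is
\begin{equation}\label{gs}
g_s(z,v)=\frac2\pi\log\frac{|v|\,|z-v^*|}{s\,|z-v|}=\frac1\pi\log\Big(1+\frac{(s^2-|z|^2)(s^2-|v|^2)}{s^2|z-v|^2}\Big),\qquad v^*=\frac{s^2}{\bar v}.
\end{equation}

\begin{lemma}\label{lem:green}
There is a constant $C_0$ with the following property. Let $b\ge1$, $B_{s-b}\subset A\subset B_{s+b}$ and $C_0b\le s-|v|\le s/2$. Then, for $z\in A\setminus\{v\}$,
\[
g_{s-3b}(z,v)-C|z-v|^{-2}\le\Gamma_A(z,v)\le g_{s+3b}(z,v)+C|z-v|^{-2}.
\]
\end{lemma}

\begin{proof}
For $p\in\C$, define $\mathfrak a(z;p)$ by interpolating $\mathfrak a(z-p)$ bilinearly in $p$. With $s_\pm=s\pm3b$, put
\[
h_\pm(z)=\mathfrak a(z;s_\pm^2/\bar v)-\mathfrak a(z-v)+\tfrac2\pi\log(|v|/s_\pm).
\]
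The reflected poles are at distance at least $(s-|v|)/2$ from $B_{s+2b}$. So $h_\pm$ and $\Gamma_A(\cdot,v)$ have the same Laplacian in $A$. By (F3), $h_\pm=g_{s_\pm}(\cdot,v)+O(|z-v|^{-2})$ on $B_{s+2b}$.

On the outer boundary of $A$, \eqref{gs} gives $\pm g_{s_\pm}\ge cb(s-|v|)|z-v|^{-2}$. Thus $\pm h_\pm\ge0$ there if $C_0$ is large. The maximum principle gives $h_-\le\Gamma_A(\cdot,v)\le h_+$ on $A$.
\end{proof}

\begin{lemma}\label{lem:exit}
Let $r^c\le R=|x|\le r^C$ and $\ell\le b\le\ell^C$. Suppose that $B_{R-b}\subset A\subset B_{R+b}$ and $x\notin A$. For $|z|\le R-b^9$, the probability $e_A(z)$ that a walk from $z$ leaves $A$ at $x$ satisfies
\[
e_A(z)=(1+O(b^{-3}))\,\cP(z,x)\,e_A(0)+\ngl.
\]
\end{lemma}

\begin{proof}
By symmetry of $\Gamma_A$, we have $e_A(z)=\frac14\sum_u\Gamma_A(u,z)$, where $u$ runs over the neighbors of $x$ in $A$. Run a walk from $u$ until it leaves $A$ or enters $B_{R-b^4}$. Until then it does not visit $z$, and it stays in an annulus of width at most $2b^4$. It leaves such an annulus with probability at least $c$ each time it moves a distance $Cb^4$. So it reaches distance $b^6$ from $x$ with probability at most $e^{-cb^2}$. Hence
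\[
e_A(z)=\sum_v\alpha_v\,\Gamma_A(v,z)+\ngl.
\]
Here the coefficients $\alpha_v\ge0$ do not depend on $z$, and $v$ runs over sites with $|v-x|\le b^6$ and $|v|=R-b^4+O(1)$. For such $v$, Lemma \ref{lem:green} and \eqref{gs} give
\[
\Gamma_A(z,v)=(1+O(b^{-3}))\,\frac{2b^4}{\pi R}\,\cP(z,x).
\]
The lemma follows by comparing with the case $z=0$.
\end{proof}

\begin{lemma}\label{lem:angle}
Let $Z$ be the exit point of $B_s$ for a walk from $0$, where $s\ge2$. For every interval $J$ of angles, $|\P(\arg Z\in J)-|J|/2\pi|\le C\log s/s$.
\end{lemma}

\begin{proof}
Let $h$ be the continuum harmonic measure of the arc $J$ in the disc of radius $s+3$. Let $d(z)$ be the distance from $z$ to the endpoints of this arc. The discrete Laplacian of $h$ is $O(d(z)^{-4})$ on $B_s$. By (F3), $\Gamma_{B_s}(0,z)\le Cd(z)/s$ for $|z|\ge s/2$, and $\sum_z\Gamma_{B_s}(0,z)\le Cs^2$. Therefore $\E h(Z)=h(0)+O(1/s)$, and $h(0)=|J|/2\pi$.

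On the outer boundary of $B_s$ we have $|h(z)-\1_J(\arg z)|\le C/d(z)$. By (F4), $\E[1/d(Z)]\le C\log s/s$.
\end{proof}

\end{document}
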